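\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sharp Uniform Decay up to the Extreme Kerr Black Hole]{Sharp Uniform Decay of Teukolsky Waves \\ up to the Extreme Kerr Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the Teukolsky equation of any spin with smooth data, compactly supported outside the event horizon, are shown to decay locally like $1/t$. The estimate is uniform in the closed range $|a|\le M$ and needs no restriction on the azimuthal modes. The rate is sharp in the extreme case. For scalar waves, boundedness and decay hold in the whole exterior.
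\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the long-time behavior of waves of spin $s\in\frac12\Z$ outside a Kerr black hole of mass $M$ and angular momentum $aM$, including the extreme case $|a|=M$. Let $r_+$ be the radius of the event horizon, and for $Z>1$ set
\[ \K_Z=\{Z^{-1}\le r-r_+\le Z\}\times S^2 . \]
We consider the Teukolsky equation (see Section~\ref{secprelim}) with smooth Cauchy data $\Psi_0=(\phi,\partial_t\phi)|_{t=0}$ supported in $\K_Z$. No symmetry is assumed.

\begin{Thm}\label{thmmain}
There are constants $C$ and $N$, depending only on $M$, $s$ and $Z$, such that for all $|a|\le M$ and all $t\in\R$,
\[ \sup_{\K_Z}|\phi(t,\cdot)|\le \frac{C}{1+|t|}\,\|\Psi_0\|_{C^N}. \]
\end{Thm}

\begin{Thm}\label{thmsharp}
Let $|a|=M$. For every $s$ there are $Z$ and data $\Psi_0$ as above with
\[ \limsup_{t\to\infty}\;t\,\sup_{\K_Z}|\phi(t,\cdot)|>0 . \]
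\end{Thm}

For scalar waves the estimate extends to the horizon and to null infinity. Let $r_*$ be the Regge--Wheeler coordinate which vanishes at $r=r_++M$.

\begin{Thm}\label{thmscalar}
Let $s=0$. There are $C$ and $N$, depending only on $M$ and $Z$, such that for all $|a|\le M$, $t\ge0$ and $r>r_+$,
\[ |\phi(t,r,\vartheta,\varphi)|\le \frac{C}{r\,\big(1+\big|t-|r_*|\big|\big)^{1/2}}\,\|\Psi_0\|_{C^N}. \]
\end{Thm}

Finster and Smoller~\cite{FS} proved local decay, without a rate, for each single azimuthal mode when $0<|a|<M$. The non-extreme case is by now well understood. Boundedness and decay hold for scalar waves~\cite{DRS} and for $s=\pm1,\pm2$~\cite{SRT}. Millet~\cite{Millet} obtained the optimal local rate $t^{-3-2|s|}$ for all spins, and proofs of nonlinear stability have appeared~\cite{Hintz, Szeftel}. In all these results $|a|$ is kept away from $M$.

Much less is known for $|a|=M$, where the red-shift degenerates and trapping meets superradiance. Aretakis~\cite{Aretakis} proved decay of axisymmetric scalar waves, and Teixeira da Costa~\cite{TdC} proved mode stability. The closest result to ours is due to Gajic~\cite{Gajic}. For scalar waves with finitely many azimuthal modes, and under a global integrability assumption on the solution, he derived tails $t^{-1}$ away from the horizon and $t^{-1/2}$ on it. These rates had been predicted in~\cite{GA, CGZ}. There are also conditional results for Maxwell fields~\cite{BT}, and decay theorems for slowly rotating extreme Kerr--Newman black holes~\cite{FGW} and for charged fields on near-extreme Reissner--Nordstr\"om black holes~\cite{Gajic2}. To our knowledge, no unconditional decay theorem was available for non-axisymmetric waves in the extreme Kerr geometry, even for $s=0$ and one azimuthal mode; compare the introductions of~\cite{FGW, Hintz2}.

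The proof runs as follows. We work with $|a|<M$, where qualitative decay allows us to use real frequencies only. All estimates are uniform in $a$, and the extreme case follows by taking a limit. The main step is a bound for the radial Green's function which is polynomial in all frequencies (Proposition~\ref{prpgreen}). For bounded frequencies it follows from mode stability and an explicit computation at the superradiant threshold; the matching of hypergeometric and Whittaker functions used there goes back to~\cite{TP} and appears also in~\cite{CGZ, Gajic}. For large frequencies we combine the Teukolsky--Starobinsky flux~\cite{TP, TdC} with two observations made in~\cite{DRS} for $s=0$ and $|a|<M$: the potential has no well, and superradiant frequencies see a large barrier. In the extreme limit this barrier moves to the horizon. However, in a suitable coordinate it keeps a fixed width, and its position costs only polynomial factors. Finally, we continue the Green's function to small complex discs (Proposition~\ref{prphol}), which gives the rate.

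\section{Preliminaries}\label{secprelim}
We set $M=1$ and
\[ b=\sqrt{1-a^2},\qquad r_+=1+b,\qquad z=r-r_+,\qquad x=z+b,\qquad \Delta=z(z+2b). \]
In the normalization of~\cite{Whiting, FS}, the Teukolsky equation is $\T\phi=0$, where
\begin{align*}
\T&=\partial_r\Delta\partial_r-\frac1\Delta\big\{(r^2+a^2)\partial_t+a\partial_\varphi-sx\big\}^2-4sr\,\partial_t+\mathcal C,\\
\mathcal C&=\partial_{\cos\vartheta}\sin^2\!\vartheta\,\partial_{\cos\vartheta}+\frac{1}{\sin^2\vartheta}\big\{a\sin^2\!\vartheta\,\partial_t+\partial_\varphi+is\cos\vartheta\big\}^2-4isa\cos\vartheta\,\partial_t .
\end{align*}
It acts on smooth functions of spin weight $s$ and commutes with $\partial_t$, $\partial_\varphi$ and $\mathcal C$. By the symmetries $(t,\varphi,s)\to(-t,-\varphi,-s)$ and $(a,\varphi,\vartheta)\to(-a,-\varphi,\pi-\vartheta)$, we may assume $t\ge0$ and $a\ge0$.

On functions proportional to $e^{-i\omega t+im\varphi}$ with $m\in s+\Z$, the operator $-\mathcal C$ becomes
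\[ \A_\omega=\A_0-2am\omega+a^2\omega^2\sin^2\vartheta+2sa\omega\cos\vartheta . \]
Here $\A_0$ has the eigenvalues $\ell(\ell+1)-s^2$ with $\ell\ge\max(|m|,|s|)$. For real $\omega$, the operator $\A_\omega$ is self-adjoint with simple eigenvalues. By the min-max principle and the form of $\mathcal C$, the eigenvalue with label $\ell$ satisfies
\begin{equation}\label{lamlow}
\lambda\ge\ell(\ell+1)-s^2-4|\omega|\ell,\qquad \lambda\ge\big(|m|-|\omega|-|s|\big)_+^2-4|s\omega| .
\end{equation}
We call $(a,m,\omega,\lambda)$ \emph{admissible} if $0\le a<1$, $\omega\in\R\setminus\{0\}$ and $\lambda$ is an eigenvalue of $\A_\omega$. We put
\begin{gather*}
\alpha=2\omega,\qquad\kappa=2r_+\omega-am,\qquad\sigma=\kappa/b,\qquad d=|\kappa|+b,\\
\delta=\min(1,|\omega|,d),\qquad \mu=\big(4+|\lambda|+\omega^2+m^2\big)^{1/2}.
\end{gather*}
Constants in $\lesssim$ do not depend on the admissible parameters. The letter $P$ denotes a bound of the form $C\mu^N$, which may change from line to line.

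We use the following weak form of the main theorems of~\cite{Millet}.

\begin{Thm}[Millet]\label{thmmillet}
Let $|a|<1$ and $s\in\frac12\Z$. Every solution with smooth, compactly supported data is $O(t^{-3/2})$ on each $\K_Z$, with a constant which depends on $a$ and on the solution.
\end{Thm}

\section{Separation of Variables and Jost Solutions}
\subsection{The Radial Equation}
With $K=\omega(r^2+a^2)-am=\omega\Delta+\alpha z+\kappa$, the radial equation reads
\begin{equation}\label{radial}
(\Delta X')'+\Big(\frac{(K-isx)^2}{\Delta}+2isK'-\lambda\Big)X=0 .
\end{equation}
Complex conjugation reverses the sign of $K$, so we may take $\omega>0$ whenever convenient. The substitution $X=\Delta^{\pm s/2}\exp(\pm i\int K/\Delta)\,v_\pm$ gives
\begin{equation}\label{gauge}
\Delta v_\pm''+2\big((1\pm s)x\pm iK\big)v_\pm'+c_\pm v_\pm=0,\qquad c_\pm=i(2s\pm1)K'\pm s-\lambda .
\end{equation}
A solution is \emph{ingoing} if $v_-$ is smooth at $z=0$. It is \emph{outgoing} if $z^{1+2s}v_+$ is smooth in $1/z$ at infinity. Our second external input is mode stability on the real axis. It is proved in~\cite{AMPW, TdC}, extending~\cite{Whiting}; see also~\cite{PV} for $a<1$.

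\begin{Thm}[Mode stability]\label{thmmode}
Let $a\le1$, let $\omega\ne0$ be real, and let $\lambda$ be an eigenvalue of $\A_\omega$. If $a=1$, assume that $\kappa\neq0$. Then no non-zero solution of~\eqref{radial} is both ingoing and outgoing.
\end{Thm}

We denote the ingoing and the outgoing solution by $X_H$ and $X_I$. For $b>0$, we define $X_H$ by the Frobenius series with $v_-(0)=1/\Gamma(1-s-i\sigma)$, which is entire in the parameters. This series vanishes identically only if all solutions are ingoing, and Theorem~\ref{thmmode} excludes this for admissible parameters.

We will also regard $(b,\omega,\alpha,\kappa,\lambda)$ as independent parameters. Then~\eqref{radial} is invariant under the scaling
\begin{equation}\label{scaling}
(z,b,\kappa,\omega)\to(\tau z,\tau b,\tau\kappa,\omega/\tau),\qquad\tau>0 .
\end{equation}

Define $y>0$ by $\sqrt\Delta=b\sinh y$, and put $u=\Delta^{1/4}X$. Primes on $u$, $q$ and $Q$ are $y$-derivatives. Equation~\eqref{radial} becomes $u''+Qu=0$, where
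\begin{gather}
Q=q^2+2isq'-\lambda-s^2-\frac14+\frac{1/4-s^2}{\sinh^2y},\label{Qdef}\\
q=\frac{K}{\sqrt\Delta}=b\omega\sinh y+\alpha\tanh\frac y2+\frac{\sigma}{\sinh y}.\label{qdef}
\end{gather}
We write $U=(u,u')$. We fix a large constant $R$ and define $J=[y_-,y_+]$ by
\[ \sqrt\Delta\,(y_-)=\frac{d}{R\mu},\qquad \sqrt\Delta\,(y_+)=\frac{R\mu}{|\omega|}. \]
The corresponding values of $z$ are denoted by $z_\pm$. For large $R$, the interval $J$ contains any prescribed compact range of $z$, and
\begin{equation}\label{length}
2\le|J|\le\log\frac{R^2\mu^2}{d|\omega|}.
\end{equation}
Moreover, $|q(y_+)|\ge R\mu/2$, and $|q(y_-)|\ge R\mu/2$ if $|\sigma|\ge R$. Set
\[ D(y)=\operatorname{dist}(y,\partial J),\qquad\nu^2=\lambda+s^2+\tfrac14-\alpha^2 . \]
Since $\sinh y_-=(1+|\sigma|)/(R\mu)$, we have on $J$
\begin{equation}\label{Qbounds}
\coth y\lesssim\mu,\qquad|q^{(j)}|\lesssim\mu\coth^jy,\qquad|Q|\lesssim\mu^2,\qquad|Q+\nu^2|\lesssim\mu^2e^{-D}.
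\end{equation}
We introduce the weight
\[ w=1\quad\text{if }\nu^2\ge\tfrac18,\qquad\qquad w=1+D\quad\text{otherwise}. \]
If $\nu^2<\frac18$, then $|\omega|\ge\frac16$ by~\eqref{lamlow}. Hence in all cases
\begin{equation}\label{wcompact}
w\lesssim\log\mu\qquad\text{on compact ranges of }z .
\end{equation}

\subsection{Estimates of the Jost Solutions}
Fix admissible $(\omega_0,\lambda_0)$, and let $\mu,d,\delta,J$ refer to this point. We allow complex parameters in the polydisc
\begin{equation}\label{polydisc}
|\omega-\omega_0|\le\delta/R,\qquad|\lambda-\lambda_0|\le1 .
\end{equation}
Let $\eta=-\int_z^\infty dz/\Delta$, so that $z=2b/(e^{-2b\eta}-1)$. Let $\eta_0$ be the point where $\sqrt\Delta=2d/(R\mu)$.

\begin{Lemma}\label{lemmajost}
For large $R$, the following holds with constants independent of $R$.
\begin{itemize}
\item[(i)] For $X_I$, the function $h_+=v_+'/v_+$ is holomorphic in $(z,\omega,\lambda)$ for $\re z>z_+/2$, and $|h_+|\lesssim\mu/\re z$.
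\item[(ii)] Let $|\sigma_0|\ge R$. For $X_H$, the function $h_-=\Delta v_-'/v_-$ is holomorphic in $(\eta,\omega,\lambda)$ for $\re\eta<\eta_0$, and $|h_-|\lesssim\mu^2\Delta(\re\eta)/|\kappa_0|$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\omega_0>0$. The Riccati equation for $h=h_+$ is
\[ h'+2i\omega_0h=g:=-h^2-\frac{2(1+s)x+2i(K-\omega_0\Delta)}{\Delta}\,h-\frac{c_+}{\Delta}. \]
On a half plane $\re z>z_0$ with $z_0\ge z_+/2$, the coefficient of $h$ in $g$ is $O(\omega_0/R)$, and the last term is $O(\omega_0\mu/z_0)$. Since $\mu/z_0\lesssim\omega_0/R$, the map
\[ h\mapsto-i\int_0^\infty e^{-2\omega_0\tau}g(z+i\tau)\,d\tau \]
is a contraction on the holomorphic functions with $|h|\le C\mu/z_0$. The resulting solution $X$ decays as $\im z\to+\infty$, which characterizes the outgoing solution~\cite[Chapter~7]{Olver}.

For $h=h_-$ we have
\[ \partial_\eta h-2i\kappa_0h=-h^2+\big(2sx+2i(K-\kappa_0)\big)h-\Delta c_- . \]
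Here $|z(\eta)|\le z(\re\eta)$ and $|\Delta(\eta)|\le\Delta(\re\eta)$. For $\re\eta<\eta_0$, the coefficient of $h$ on the right is therefore $O(|\kappa_0|/R)$, and $|\Delta c_-|\lesssim\mu^2\Delta(\re\eta)\lesssim\kappa_0^2/R^2$. We argue as before, integrating along $\eta-i\tau\operatorname{sgn}\kappa_0$. By uniqueness, the fixed point has period $i\pi/b$. It is thus a holomorphic function of $z$ which vanishes at $z=0$, so that $v_-$ is smooth.
\end{proof}

Both constructions also work for $b=0$, where $\eta=-1/z$ and the ingoing solution is again characterized by its decay along the ray. They respect the scaling~\eqref{scaling}. By dominated convergence in the iteration, $h_+$ depends continuously on $(b,\omega,\alpha,\kappa,\lambda)$ as long as $\omega\ne0$, and so does $h_-$ as long as $\kappa\ne0$.

\subsection{Different Cases and Limit Equations}\label{seclimit}
Every sequence of admissible parameters with $\omega>0$ has a subsequence along which $\sigma$ converges in $[-\infty,\infty]$ and one of the following holds:
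\begin{itemize}
\item[(B1)] $\mu$ is bounded, $(b,m,\omega,\lambda)$ converges, and $\lim d\omega>0$.
\item[(B2)] $\mu$ is bounded, $(b,m,\omega,\lambda)$ converges, and $d\omega\to0$.
\item[(L1)] $\mu\to\infty$ and $\lambda/\mu^2\to0$.
\item[(L2)] $\mu\to\infty$ and $\lambda/\mu^2\to\hat\lambda>0$.
\end{itemize}
In case (L1), \eqref{lamlow} gives $|m|\le\omega+o(\mu)$. Thus $\omega,\kappa\gtrsim\mu$ and $\sigma\to+\infty$.

Consider case (B2). There are two possibilities. If $\omega\to0$, then $\alpha\to0$ and $\nu\to\nu_\infty=\ell+\frac12$ with $\ell\ge|s|$. Otherwise $d\to0$, the limit of $\alpha$ is positive, and $\nu_\infty$ is non-negative or imaginary. In this second case $\omega$ and $a$ are within $O(d)$ of their limits, so that
\begin{equation}\label{nuclose}
|\nu^2-\nu_\infty^2|\lesssim d\lesssim e^{-|J|}.
\end{equation}

By~\eqref{scaling}, the equation has an explicitly solvable limit near each end of $J$. In the following formulas $\alpha,\nu,\sigma$ denote the limiting values, $W_{\cdot,\cdot}$ is the Whittaker function, and $\mathbf F$ is the regularized hypergeometric function.
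\begin{itemize}
\item Near $y_+$ we have $q=\alpha+\tau$ with $\tau=\omega z$, and $u_I=\tau^{-1/2}W_{i\alpha-s,\nu}(-2i\tau)$.
\item Near $y_-$, if $\sigma=\pm\infty$, we have $q=\alpha+\tau$ with $\tau=\kappa/z$, and $u_H=\tau^{-1/2}W_{i\alpha+s,\nu}(-2i\tau)$.
\item Near $y_-$, if $\sigma$ is finite,
\[ v_-=\mathbf F\big(\tfrac12-s-i\alpha+\nu,\ \tfrac12-s-i\alpha-\nu;\ 1-s-i\sigma;\ -z/2b\big). \]
\end{itemize}
Let $\xi$ be the distance in $y$ from the respective end, suitably shifted. By~\cite[\S13.14, \S15.8]{DLMF}, as $\xi\to\infty$ these solutions behave, up to a non-zero factor, like
\begin{equation}\label{asy}
\begin{cases}\gamma(\nu)e^{\nu\xi}&\text{if }\nu>0,\\ \gamma(0)\,\xi&\text{if }\nu=0,\\ \Gamma(2\nu)\gamma(\nu)e^{\nu\xi}+\Gamma(-2\nu)\gamma(-\nu)e^{-\nu\xi}&\text{if }\nu\in i\R\setminus\{0\}.\end{cases}
\end{equation}
Here $\gamma$ stands for
\[ \gamma_I(\nu)=\frac{e^{i\pi\nu/2}}{\Gamma(\frac12+\nu+s-i\alpha)},\qquad\gamma_H(\nu)=\frac{k_\sigma(\nu)}{\Gamma(\frac12+\nu-s-i\alpha)}, \]
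with $k_\sigma(\nu)=1/\Gamma(\frac12+\nu+i\alpha-i\sigma)$ for finite $\sigma$ and $k_{\pm\infty}(\nu)=e^{\pm i\pi\nu/2}$.

\begin{Lemma}\label{lemmagamma}
If $\nu\ge0$, then $\gamma_H(\nu)\gamma_I(\nu)\neq0$. If $\nu=i\beta$ with $\beta>0$, then
\[ |\gamma_H(i\beta)\gamma_I(i\beta)|<|\gamma_H(-i\beta)\gamma_I(-i\beta)| . \]
\end{Lemma}
\begin{proof}
The first claim holds because either $\alpha\ne0$ or $\nu=\ell+\frac12>|s|$. In the second case $\alpha>0$. From $|\Gamma(\frac12+i\tau)|^2=\pi/\cosh\pi\tau$ we get $|k_\sigma(i\beta)/k_\sigma(-i\beta)|\le e^{\pi\beta}$ for every $\sigma$. The exponential in $\gamma_I$ contributes $e^{-\pi\beta}$ to the quotient of the two sides. By the reflection formula, this quotient is therefore at most
\[ \frac{|\cos\pi(s+i(\beta-\alpha))|}{|\cos\pi(s+i(\beta+\alpha))|}=\bigg(\frac{\cos^2\pi s+\sinh^2\pi(\beta-\alpha)}{\cos^2\pi s+\sinh^2\pi(\beta+\alpha)}\bigg)^{1/2}<1 .\qedhere \]
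\end{proof}

It remains to control $X_H$ for bounded $\sigma$. Write~\eqref{gauge} for $v_-$ in the variable $\zeta=\mu^2z/b$ and divide by $\mu^2$. The leading coefficient is $\zeta(2+\zeta/\mu^2)$, and all coefficients are polynomials in $\zeta$ and in the bounded parameters
\[ \sigma,\qquad\mu^{-2},\qquad\alpha\mu^{-2},\qquad b\omega\mu^{-2},\qquad\lambda\mu^{-2}. \]
The point $z_-$ corresponds to $\zeta\asymp1$. If $\mu\to\infty$, we are in case (L2), and the limit equation is $2\zeta v''+2(1-s-i\sigma)v'=\hat\lambda v$. Hence, after normalization and locally uniformly in $Y>0$ with derivatives,
\begin{equation}\label{bessel}
u_H(Y/\mu)\to\sqrt Y\,I_{-s-i\sigma}\big(\sqrt{\hat\lambda}\,Y\big),
\end{equation}
where $I$ is the modified Bessel function. Thus no limit of $v_-$ vanishes identically: use~\eqref{bessel} in case (L2), Theorem~\ref{thmmode} in case (B1), and Lemma~\ref{lemmagamma} in case (B2). By compactness, for $|\sigma_0|\le R$,
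\begin{equation}\label{frob}
\sup_{[0,z_-]}\big(|v_-|+|\partial_\zeta v_-|\big)\lesssim1\ \text{ on~\eqref{polydisc}},\qquad\big(|v_-|+|\partial_\zeta v_-|\big)(z_-)\gtrsim1\ \text{ at its center}.
\end{equation}

We now normalize the Jost solutions. We require $u_I(y_+)=1$, and $u_H(y_-)=1$ if $|\sigma_0|>R$. If $|\sigma_0|\le R$, we let $u_H$ be $v_-$ times its gauge factor, with this factor equal to one at $y_-$. By Lemma~\ref{lemmajost} and~\eqref{frob}, the vectors $E_-=U_H(y_-)$ and $E_+=U_I(y_+)$ are holomorphic on~\eqref{polydisc}, and
\begin{equation}\label{Ebounds}
|E_\pm|\le P\ \text{ on~\eqref{polydisc}},\qquad|E_\pm|\gtrsim1\ \text{ at its center}.
\end{equation}

\section{The Green's Function for Bounded Frequencies}\label{secbounded}
The Wronskian $W=u_Hu_I'-u_H'u_I$ is non-zero by Theorem~\ref{thmmode}. Let $G$ be the symmetric Green's function with $G(y,y')=u_H(y)u_I(y')/W$ for $y\le y'$.

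\begin{Prp}\label{prpgreen}
For all admissible parameters and all $y\le y'$ in $J$,
\[ |U_H(y)|\,|U_I(y')|\le P\,w(y)\,w(y')\,|W| . \]
\end{Prp}

Since $|Q|\lesssim\mu^2$, every solution satisfies $|U(y)|\lesssim\mu\max_I|u|$ for any interval $I\subset J$ of length $1/\mu$ within distance $2/\mu$ of $y$. It therefore suffices to prove
\begin{equation}\label{goal}
|G(y,y')|\le P\,w(y)\,w(y')\qquad\text{on }J\times J .
\end{equation}
If this failed, there would be a sequence whose $j$-th member violates~\eqref{goal} with $P=j\mu^j$. So it is enough to prove~\eqref{goal} for the late members of a sequence in each of the four cases of Section~\ref{seclimit}. In this and the next section, constants may depend on the sequence.

\begin{proof}[Proof in case (B1)]
In the variable $z$, the intervals $J$ converge to a compact interval. The Jost solutions converge to those of the limit equation, for which $\omega\neq0$, and $\kappa\neq0$ if $b=0$. The limiting Wronskian is non-zero by Theorem~\ref{thmmode}, so $G$ is bounded.
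\end{proof}

\begin{proof}[Proof in case (B2)]
Now $|J|\to\infty$. Put $\hat\nu=\nu$ if $\nu_\infty\ne0$, and $\hat\nu=0$ otherwise. By~\eqref{Qbounds} and~\eqref{nuclose}, $|Q+\hat\nu^2|\lesssim e^{-D}$. We apply variation of constants relative to $u''=\hat\nu^2u$, starting from $y_-$. Gronwall's inequality gives on all of $J$
\[ |u_H(y)|\lesssim e^{\re\hat\nu\,(y-y_-)}\quad\text{if }\nu_\infty\ne0,\qquad|u_H(y)|\lesssim1+y-y_-\quad\text{if }\nu_\infty=0 . \]
For the second bound on the right half of $J$, note that the Volterra kernel $y-\tilde y$ is at most $D(\tilde y)$ there. The same bounds hold for $u_I$ with $y_+-y$ in place of $y-y_-$.

The vectors $E_\pm$ and the potentials near $y_\pm$ converge to those of the limit equations. By dominated convergence, the integrals up to the midpoint of $J$ in the variation of constants formula converge as well. At the midpoint, $U_H$ and $U_I$ are therefore given by~\eqref{asy}, with $\hat\nu$ in the exponents and with relative error $o(1)$. We evaluate $W$ there and use Lemma~\ref{lemmagamma}.
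\begin{itemize}
\item If $\nu_\infty>0$, then $|W|\gtrsim e^{\hat\nu|J|}$, and so $|G|\lesssim1$.
\item If $\nu_\infty=i\beta$, then $W$ is, up to $o(1)$, a difference of two terms whose moduli are proportional to $|\gamma_H(\pm i\beta)\gamma_I(\pm i\beta)|$. Hence $|W|\gtrsim1$ and $|G|\lesssim1$.
\item If $\nu_\infty=0$, then $|W|\gtrsim|J|$ and $w=1+D$. For $y\le y'$ we obtain
\[ |G(y,y')|\lesssim\frac{(1+y-y_-)(1+y_+-y')}{|J|}\lesssim w(y)\,w(y') .\qedhere \]
\end{itemize}
\end{proof}

\section{The Green's Function for Large Frequencies}
In this section $\omega>0$ and $\mu\to\infty$. At the endpoints of $J$ we put $p=q\sqrt{1-\lambda/q^2}$.

\begin{Lemma}\label{lemmaends}
We have $u_I'/u_I=ip+o(\mu)$ at $y_+$. If $|\sigma|\to\infty$, then $u_H'/u_H=-ip+o(\mu)$ at $y_-$.
\end{Lemma}
\begin{proof}
Let $g$ be the respective logarithmic derivative. The half planes in Lemma~\ref{lemmajost} contain complex $y$-discs about $y_\pm$ of radius $\gtrsim\tanh y_\pm$. On these discs $g=\pm iq+O(\mu)$, with a constant independent of $R$. Since $\coth y_\pm=o(\mu)$, Cauchy's estimate gives $g'(y_\pm)=o(\mu^2)$. The Riccati equation $g^2=-Q-g'$ then yields $g^2=-p^2+o(\mu^2)$. The sign is determined by $|q|\ge R\mu/2$.
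\end{proof}

\begin{proof}[Proof of~\eqref{goal} in case (L1)]
Here $|J|$ and $\coth y$ are bounded, $q\asymp\mu$ on $J$, and $Q=q^2(1+o(1))$. Also $Q',Q''=O(\mu^2)$ and $\im Q=O(\mu)$. So the WKB solutions $Q^{-1/4}\exp(\pm i\int\sqrt Q)$ have relative error $O(1/\mu)$ on $J$, and their exponents have bounded real part~\cite[Chapter~6]{Olver}. By Lemma~\ref{lemmaends}, $u_H$ and $u_I$ are proportional to the two different WKB solutions, up to a relative error $o(1)$. Hence $|G|\lesssim1/\mu$.
\end{proof}

For the rest of the section we are in case (L2). Fix $y'$ in the interior of $J$ and let $u=G(\cdot,y')$, so that $u''+Qu=\delta_{y'}$. We put
\[ V=\re Q,\qquad B=1+|U(y_-)|+|U(y_+)| . \]
We first bound $u$ in terms of $B$, and then bound $B$.

\subsection{An A-Priori Estimate}
\begin{Lemma}\label{lemmawell}
For $|\tau|\le1$, the set $\{V\le\tau\}$ is an interval.
\end{Lemma}
\begin{proof}
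The function $f=\Delta(V-\tau)=K^2+(\frac14-s^2)b^2-(\lambda+s^2+\frac14+\tau)\Delta$ is a polynomial in $r$ with $f'''=24\omega^2r>0$. If $f'(r_+)\le0$, then by convexity of $f'$ the function $f$ first decreases and then increases, and the claim follows. Otherwise
\[ 4\omega r_+\kappa>2b\,(\lambda+s^2+\tfrac14+\tau). \]
Then $\sigma\gtrsim\mu$, and so $f(r_+)=b^2(\sigma^2+\frac14-s^2)>0$. By Rolle's theorem $f$ has at most three zeros beyond $r_+$, counted with multiplicity. It is positive at both ends, so it has at most two.
\end{proof}

\begin{Lemma}\label{lemmagronwall}
Let $I\subset J$ be an interval of length $O(\log\mu)$ on which $V\ge-1$. Then $\sup_I(1+|U|)\le P\inf_I(1+|U|)$.
\end{Lemma}
\begin{proof}
Set $\Lambda^2=|q^2-\lambda|+\coth^2y$. On $I$ we have $|V-\Lambda^2|\lesssim\coth^2y$. Away from $y'$, the energy $E=|u'|^2+\Lambda^2|u|^2$ therefore satisfies
\[ \frac{|E'|}{E}\lesssim\coth y+\frac{|q'|}{\sqrt{|q^2-\lambda|}}+\frac{|\Lambda'|}{\Lambda}. \]
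The functions $q$ and $\Lambda^2$ are piecewise rational in $e^y$, with boundedly many pieces of bounded degree. So they have boundedly many intervals of monotonicity. Since $|q|\lesssim\sqrt\lambda$ and $1\le\Lambda\lesssim\mu$, the integral of the right side is $O(\log\mu)$. At $y'$, the function $\sqrt E$ jumps by at most one.
\end{proof}

\begin{Lemma}\label{lemmaapriori}
On $J$ we have $|U(y)|\le P\,w(y)\,\big(B+w(y')\big)$.
\end{Lemma}
\begin{proof}
As $|Q|\lesssim\mu^2$, it suffices to bound $|u|$. Let $J_0=\{D\ge6\log\mu\}$, which is either empty or an interval $[y_L,y_R]$. By~\eqref{Qbounds},
\begin{equation}\label{small}
\sup_{J_0}|Q+\nu^2|\lesssim\mu^{-4},\qquad\int_{J_0}|Q+\nu^2|\,(1+D)\le\mu^{-3}.
\end{equation}
If $\nu^2<0$, the energy $E_0=|u'|^2-\nu^2|u|^2$ satisfies, away from $y'$,
\begin{equation}\label{E0}
\big|(\sqrt{E_0})'\big|\le|Q+\nu^2|\,|u| .
\end{equation}
We define
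\[ I=\{V\le0\}\cap J\quad\text{if }\nu^2\le-1/\mu,\qquad I=\{V\le2/\mu\}\cap J\quad\text{otherwise}. \]
By Lemma~\ref{lemmawell}, each component of $J\setminus I$ contains an endpoint of $J$. In the second case $I\supset J_0$, so Lemma~\ref{lemmagronwall} applies to these components. In the first case a component may contain $J_0$, but then $1+E_0$ changes only by a bounded factor across $J_0$, by~\eqref{small} and~\eqref{E0}. In both cases,
\begin{equation}\label{outside}
|U|\le PB\qquad\text{on }J\setminus I\text{ and on }\partial I .
\end{equation}
Multiplying the equation by $\bar u$ gives, on any interval $[y_1,y_2]$,
\begin{equation}\label{energy}
\int_{y_1}^{y_2}|u'|^2-V|u|^2\le\re(u'\bar u)\Big|_{y_1}^{y_2}+|u(y')|\,1_{[y_1,y_2]}(y').
\end{equation}

Suppose first that $\nu^2\notin(-1/\mu,0)$ or $J_0=\emptyset$. Then $\int_IV_+\,(1+D)=o(1)$ by~\eqref{small}. Moreover, $|u|\le PB+\sqrt D\,\|u'\|_{L^2(I)}$ on $I$ by~\eqref{outside}. So~\eqref{energy} yields
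\[ \int_I|u'|^2+V_-|u|^2\lesssim PB^2+|u(y')| . \]
It follows that $\|u'\|_{L^2(I)}\lesssim PB+\sqrt{D(y')}$, which proves the claim when $w=1+D$. If $w=1$, then $V\le-\frac1{16}$ on $J_0$. In this case the last display gives $\sup|u|^2\le P(B^2+\sup|u|)$, and hence $|u|\le PB$.

It remains to treat the case $-1/\mu<\nu^2<0$ with $J_0\ne\emptyset$. For $y\ge y_R$, formula~\eqref{qdef} shows that $q\ge\alpha-O(\mu^{-5})$, so $V\ge-1$. By Lemma~\ref{lemmagronwall}, $|U|\le PB$ on $[y_R,y_+]$. Let $S=\sup_{J_0}|u'|$. On $J_0$ we have
\begin{equation}\label{linear}
|u|\le|u(y_L)|+PB+DS .
\end{equation}
Integrating~\eqref{E0} from $y_R$ and using~\eqref{small}, we get $S\le PB+2\mu^{-3}|u(y_L)|$. Let $y_1$ be the left endpoint of $I$, and let $A$ be the maximum of $|u|$ on $[y_1,y_L]$. This interval has length at most $6\log\mu$, and $V\le2/\mu$ on it. Thus~\eqref{outside} and~\eqref{energy} give
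\[ A^2\lesssim PB^2+\log\mu\int_{y_1}^{y_L}|u'|^2\lesssim PB^2+\frac{\log^2\mu}{\mu}\,A^2+A\,(S+1)\log\mu . \]
Inserting the bound for $S$, we obtain $A\le PB$ and $S\le PB$. Now~\eqref{linear} gives the claim.
\end{proof}

\subsection{The Teukolsky--Starobinsky Flux}
\begin{Lemma}\label{lemmaflux}
There is a real quadratic form $F$ on the solutions of $u''+Qu=0$ with the following properties. For each $y\in J$, it is a quadratic form in $U(y)$ with coefficients bounded by $P$. Moreover,
\begin{align*}
|U_I(y_+)|^2&\le P\,F(u_I),\\
|U_H(y_-)|^2&\le-P\,F(u_H)&&\text{if }\sigma\to+\infty,\\
|U_H(y_-)|^2&\le P\,|F(u_H)|&&\text{if }\sigma\to-\infty .
\end{align*}
\end{Lemma}
\begin{proof}
Let $n=2|s|$, and choose the sign in~\eqref{gauge} such that $\pm s=-n/2$. Differentiate this equation $n$ times. The terms containing $v^{(n-1)}$ cancel, and $v^{(n)}$ solves the same equation with $s$ replaced by $-s$. In the variable $y$, this says that an operator
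\[ T=\prod_{j=1}^n\big(q\pm i\partial_y+ie_j\coth y\big) \]
with constants $e_j$ maps solutions for spin $s$ to solutions for spin $-s$. The latter have the potential $\overline Q$. Therefore $\overline{Tu}$ solves the same equation as $u$, and
\[ F(u)=\tfrac12\im\big(u'\,\overline{Tu}-u\,\overline{(Tu)'}\big) \]
does not depend on $y$. We eliminate the higher derivatives with the equation. Then~\eqref{Qbounds} gives the bound on the coefficients.

Suppose that $u'=(ig+o(\mu))u$ at an endpoint of $J$, where $g\in\{p,-p\}$ and $\coth y=o(\mu)$. Then $u^{(j)}=((ig)^j+o(\mu^j))u$ there, and consequently
\[ F(u)=\big(g\,(q\mp g)^n+o(\mu^{n+1})\big)|u|^2 . \]
Since $(q+p)(q-p)=\lambda\gtrsim\mu^2$, the numbers $p$, $q+p$ and $q-p$ are all of size $\mu$ and have the sign of $q$. We have $q(y_+)>0$, and $q(y_-)$ has the sign of $\sigma$. Lemma~\ref{lemmaends} now gives the result.
\end{proof}

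\subsection{The Barrier}
\begin{Lemma}\label{lemmabarrier}
Assume that $\sigma$ is bounded or tends to $-\infty$. Then there is an interval $I_*\subset J$ of fixed positive length on which $V\le-\lambda/2$ and $w\lesssim1$. For bounded $\sigma$ one can take $I_*=[c,2c]$ with any small constant $c$.
\end{Lemma}
\begin{proof}
Write $q=q_1+\sigma/\sinh y$, and fix $c$ so small that $0\le q_1\le\sqrt\lambda/4$ on $(0,2c]$. If $|\sigma|/\sinh c\le\sqrt\lambda/4$, we take $I_*=[c,2c]$.

Otherwise $\sigma\to-\infty$. Then $q$ is increasing and has a zero $y_0>c$. At this zero $\omega\Delta\le|\kappa|$, so that $\omega\sqrt\Delta\le\sqrt{\omega|\kappa|}\lesssim\mu$. Hence all three terms in~\eqref{qdef} are $O(\mu)$ at $y_0$. Their logarithmic derivatives are bounded by $\coth c$ for $y\ge c$. It follows that $|q|\le\sqrt\lambda/2$ on $I_*=[y_0,y_0+c']$ for a fixed $c'>0$. This interval lies in $J$, because $\pm q(y_\pm)\ge R\mu/2$.

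If $w\not\equiv1$, then $\alpha\gtrsim\mu$. In this case $|\sigma|/\sinh y_0=q_1(y_0)\gtrsim\mu$, so $\sinh y_0\lesssim\sinh y_-$ and $D\lesssim1$ on $I_*$.
\end{proof}

\begin{proof}[Proof of~\eqref{goal} in case (L2)]
By Lemma~\ref{lemmaapriori}, it suffices to show that $B\le Pw(y')$. Put $H=w(y')(B+w(y'))$. Let $F_-$ and $F_+$ be the fluxes of $u$ to the left and to the right of $y'$. Since $u'$ jumps by one,
\[ |F_+-F_-|\le P\big(1+|U(y')|\big)\le PH . \]
If $\sigma\to+\infty$, Lemma~\ref{lemmaflux} gives $B^2\le P(1+F_+-F_-)\le PH$, and the claim follows.

In the other cases, let $y_*$ be the midpoint of $I_*$. On $I_*$ we have $|u|''\ge\frac\lambda2|u|-\delta_{y'}$ in the sense of distributions. The maximum principle and Lemma~\ref{lemmaapriori} give, for some $c_1>0$,
\[ |U(y_*)|\lesssim1+e^{-c_1\mu}\big(B+w(y')\big). \]
One of the fluxes $F_\pm$ can be evaluated at $y_*$. Hence $|F_-|+|F_+|\le P|U(y_*)|^2+PH$. We claim that
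\begin{equation}\label{close}
B^2\le P\,|U(y_*)|^2+PH .
\end{equation}
This finishes the proof, because the term $Pe^{-2c_1\mu}B^2$ can be absorbed. For $\sigma\to-\infty$, \eqref{close} follows from Lemma~\ref{lemmaflux}.

For bounded $\sigma$, Lemma~\ref{lemmaflux} controls only $U(y_+)$. To control $U(y_-)$, we use~\eqref{bessel} and the exponential growth of the Bessel function. They give a large constant $Y$ such that at $y_1=Y/\mu>y_-$ the quotient $g=u_H'/u_H$ satisfies $\re g\ge0$ and $|g|\lesssim\mu$. For large $Y$ we also have $V\le-\lambda/4$ on $[y_1,y_*]$. The interval $[y_-,y_1]$ has length $O(1/\mu)$, so
\[ u'(y_1)=g\,u(y_1)+O(1),\qquad|U(y_-)|\le P\big(1+|u(y_1)|\big). \]
Let $A$ be the maximum of $|u|$ on $[y_1,y_*]$. Then~\eqref{energy} gives $A^2\lesssim|U(y_*)|^2+A$. Hence $|U(y_-)|\le P(1+|U(y_*)|)$, which proves~\eqref{close}.
\end{proof}

This completes the proof of Proposition~\ref{prpgreen}.

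\section{Holomorphic Extension}
\begin{Prp}\label{prphol}
Let $(\omega_0,\lambda_0)$ be admissible. For a suitable $P$, the Green's function is holomorphic on the polydisc $|\omega-\omega_0|,|\lambda-\lambda_0|\le\delta/P$, and the estimate of Proposition~\ref{prpgreen} holds there.
\end{Prp}
\begin{proof}
Let $|\omega-\omega_0|,|\lambda-\lambda_0|\le\varepsilon\delta$ with $\varepsilon\le1/(2R)$. We mark quantities at the center with a superscript $0$. From~\eqref{qdef} and the definition of $J$,
\[ |Q-Q^0|\le P\varepsilon\,\big(e^{-D}+\delta\big)\qquad\text{on }J . \]
Since $d|\omega_0|\ge\delta^2$, \eqref{length} implies $\delta(1+|J|)^3\le P$. Thus $\int_Jw^2|Q-Q^0|\le P\varepsilon$. By~\eqref{Ebounds} and Cauchy's estimate, also $|E_\pm-E_\pm^0|\le P\varepsilon$.

Write the equation as a first order system for $U$, with the boundary conditions $U(y_\pm)\in\mathbb{C}E_\pm$. Substitute
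\[ U=\Big(1+\sum_\pm\chi_\pm\frac{(E_\pm-E^0_\pm)(E_\pm^0)^*}{|E_\pm^0|^2}\Big)\tilde U, \]
where $\chi_\pm$ are cutoffs with $\chi_\pm(y_\pm)=1$, supported within distance one of $y_\pm$. Then $\tilde U$ satisfies the unperturbed boundary conditions, and its coefficient matrix differs from the unperturbed one by $O(P\varepsilon)$ in $L^1(J,w^2dy)$.

The entries of the unperturbed Green's matrix are, up to sign, the entries of $U_H\otimes U_I/W$. By Proposition~\ref{prpgreen} they are bounded by $Pw(y)w(y')$. So for $\varepsilon\le1/P$ the Neumann series converges in the norm $\sup|\tilde U|/w$, and the perturbed Green's matrix obeys the same bound. In particular $W\neq0$, so that $G$ is holomorphic.
\end{proof}

\section{Integral Representation and Proof of Decay}\label{secdecay}
Let $a<1$. Choose a smooth function $\chi(t)$ which vanishes for $t\le0$ and equals one for $t\ge1$. Then $\psi=\chi\phi$ is the forward solution of $\T\psi=f$ with $f=[\T,\chi]\phi$. By finite speed of propagation and local energy estimates, $f$ is supported in $[0,1]\times\K_{Z'}$, and each of its $C^N$-norms is bounded by a $C^{N'}$-norm of $\Psi_0$. All of this is uniform in $a$.

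We denote the azimuthal modes by an index $m$, and put $\hat\psi=\int e^{i\omega t}\psi\,dt$. We also set
\[ g(\omega,\lambda;r,r')=\Delta(r)^{-1/4}\Delta(r')^{-1/4}\,G(y,y'). \]

\begin{Lemma}\label{lemmarep}
For real $\omega\neq0$,
\begin{equation}\label{rep}
\hat\psi_m(\omega,r)=\int g(\omega,\A_\omega;r,r')\,\hat f_m(\omega,r')\,dr' .
\end{equation}
\end{Lemma}
\begin{proof}
By Theorem~\ref{thmmillet}, $\hat\psi_m$ is holomorphic for $\im\omega>0$ and continuous up to the real axis, locally uniformly in space. Let $S$ be an eigenfunction of $\A_\omega$ with eigenvalue $\lambda$. Then $X=\int\hat\psi_mS\,d\cos\vartheta$ solves~\eqref{radial} with the source $\int\hat f_mS\,d\cos\vartheta$. We must show that $X$ is proportional to $X_H$ to the left of the support of the source, and to $X_I$ to the right of it.

The standard energy inequality shows that $r\psi_m$ grows at most exponentially in $L^2(dr_*\,d\cos\vartheta)$. So for large $\im\omega$ we have $rX\in L^2(dr_*)$. The claim then holds, because all other solutions grow exponentially at the respective end.

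Now start from a real $\omega_0\ne0$. The operator $\A_\omega-\A_0$ is bounded, and the spectral gaps of $\A_0$ tend to infinity. Over a large disc in the $\omega$-plane, the given eigenvalue therefore belongs to a finite group which is separated from the rest of the spectrum. The discriminant of this group has no real zeros, so its zeros are isolated. Hence $(\lambda,S)$ can be continued analytically along a path in the upper half plane from $\omega_0$ to large $\im\omega$. The Wronskians of $X$ with $X_H$ and with $X_I$, taken at fixed points on either side of the source, are holomorphic along this path and vanish near its end. By continuity they vanish at $\omega_0$.
\end{proof}

\begin{Lemma}\label{lemmaconormal}
There is $N$ such that for $j\le2$ and $Z^{-1}\le z\le Z$,
\[ \big\|\partial_\omega^j\hat\psi_m(\omega,r)\big\|_{L^2(S^2)}\lesssim\delta^{-j}\,(1+|\omega|+|m|)^{-4}\,\|f\|_{C^N}. \]
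\end{Lemma}
\begin{proof}
Let $\chi_L$, $L=1,2,4,\ldots$, be a smooth dyadic partition of unity on $\R$, with $\chi_L$ supported in $[-2L,2L]$. In this proof, $P$ denotes a polynomial bound in $\Lambda=L+|\omega|+|m|$.

For any $k$, the function $\theta(\lambda)=\chi_L(\lambda)(\lambda+i)^{-k}$ satisfies $\int(1+\tau^2)|\hat\theta(\tau)|\,d\tau\lesssim L^{-k}$. We express $\theta(\A_\omega)$ through the unitary group $e^{i\tau\A_\omega}$, differentiate with Duhamel's formula, and apply the result to $(\A_\omega+i)^k\hat f_m$. This shows that $\chi_L(\A_\omega)\hat f_m$ and its first two $\omega$-derivatives are $O(\Lambda^{-k})$ in $L^2(S^2)$, for every $k$, in terms of a suitable $C^N$-norm of $f$.

Fix $\omega_0$. By~\eqref{lamlow}, the operator $\A_{\omega_0}$ has at most $P$ eigenvalues in $[-5L,5L]$. Let $\varepsilon=\delta/P$, and let $\Omega$ be the union of those components of the complex $\varepsilon$-neighborhood of the spectrum of $\A_{\omega_0}$ which meet $[-3L,3L]$. For $P$ large, $\Omega$ is a union of discs centered in $[-4L,4L]$. By Proposition~\ref{prphol} and~\eqref{wcompact}, the function $g$ is holomorphic and bounded by $P$ for $\lambda\in\overline\Omega$ and $|\omega-\omega_0|\le\varepsilon$.

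For $|\omega-\omega_0|\le\varepsilon/P$ we have $\|(\lambda-\A_\omega)^{-1}\|\le2/\varepsilon$ on $\partial\Omega$, and this contour has length at most $P\varepsilon$. Therefore
\[ H(\omega)=\frac1{2\pi i}\oint_{\partial\Omega}g(\omega,\lambda;r,r')\,(\lambda-\A_\omega)^{-1}\,d\lambda \]
is holomorphic and bounded by $P$ on this disc. Cauchy's estimate gives $\|\partial_\omega^jH(\omega_0)\|\le P\delta^{-j}$. For real $\omega$ near $\omega_0$ we have $g(\omega,\A_\omega)\chi_L(\A_\omega)=H(\omega)\chi_L(\A_\omega)$. It remains to choose $k$ large and to sum over $L$ in~\eqref{rep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Times $t\le1$ are covered by local estimates, so let $t\ge1$. We have
\[ \psi_m(t)=\frac1{2\pi}\int_\R e^{-i\omega t}\,\hat\psi_m(\omega)\,d\omega,\qquad\delta\ge\min\Big(1,|\omega|,\Big|\omega-\frac{am}{2r_+}\Big|\Big). \]
Split the integral with a smooth cutoff to the $1/t$-neighborhoods of the two points $0$ and $am/(2r_+)$. By Lemma~\ref{lemmaconormal}, these neighborhoods contribute $O(1/t)$. In the remainder we integrate by parts twice and obtain $O(t^{-2}\int_{1/t}^\infty\tau^{-2}d\tau)=O(1/t)$. The bounds are summable in $m$, so
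\[ \|\psi(t,r)\|_{L^2(S^2)}\lesssim t^{-1}\,\|f\|_{C^N}. \]
The same estimate applies to $\mathcal C\psi$, $\partial_t\psi$, $\partial_t^2\psi$ and $\partial_t\partial_\varphi\psi$. It therefore controls the spin-weighted Laplacian of $\psi$ in $L^2(S^2)$, and the Sobolev embedding gives the pointwise bound.

This proves the theorem uniformly for $a<1$. In the coordinates $(t,z,\vartheta,\varphi)$, the coefficients of $\T$ converge smoothly on compact sets as $a\to1$. For fixed data and fixed $t$ the solutions thus converge, and the estimate holds for $a=1$ as well.
\end{proof}

\section{Sharpness of the Rate}
\begin{proof}[Proof of Theorem~\ref{thmsharp}]
Let $a=1$, so that $\kappa=2\omega-m$. For $\omega\ne0,m/2$, the Green's function is the limit of those with $a<1$, as in case (B1). By dominated convergence, the representation~\eqref{rep} and the bound $|g|\le P$ on compact sets remain valid.

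Fix a large $m>0$. Let $S$ be the normalized real ground state of $\A_{m/2}$. By the min-max principle and~\eqref{lamlow}, its eigenvalue is $m^2/4+O(m)$. At $\omega=m/2$ we therefore have $\alpha=m$ and $\nu=i\beta$ with $0<\beta<\alpha$. In particular, both $\gamma_H(i\beta)$ and $\gamma_H(-i\beta)$ are non-zero.

Follow this eigenvalue as $\kappa\searrow0$. The argument for case (B2) applies with $y=\log z$ and $\sigma=+\infty$. Here $|J|=-\log\kappa+\text{const}+o(1)$ and $\nu=i\beta+O(\kappa)$. It gives, on compact ranges of $z$,
\[ u_H=c_+\kappa^{-i\beta}u_++c_-\kappa^{i\beta}u_-+o(1),\qquad c_+c_-\neq0 . \]
The functions $u_\pm$ are the solutions for $\kappa=0$ with $u_\pm\sim z^{\pm i\beta}$ as $z\to0$. By Lemma~\ref{lemmagamma}, $W$ stays away from zero. Hence $g=g_\infty(\log\kappa;r,r')+o(1)$, where $g_\infty$ is continuous and periodic in $\log\kappa$ with period $\pi/\beta$. Different values of $\kappa^{2i\beta}$ give non-proportional limits of $u_H$. The corresponding values of $g_\infty$ therefore differ by a non-zero multiple of $X_I(r)X_I(r')$.

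Choose $f=f_1(t)f_2(r)S(\vartheta)e^{im\varphi}$ with test functions $f_1,f_2$ such that $\hat f_1(m/2)\ne0$ and $\int X_If_2\,dr\neq0$. Take $f_1$ supported in $t<0$. Then the forward solution $\psi$ has smooth, compactly supported data at $t=0$, and it solves $\T\psi=0$ for $t\ge0$. Fix $r$ with $X_I(r)\ne0$, and let $h(t)$ be the component of $\psi_m(t,r)$ along $S$.

In~\eqref{rep}, the higher eigenvalues contribute $o(1)$ to $\hat h$ as $\kappa\to0$. Indeed, $|g|\le P$, the function $S$ is smooth, and its projection onto the higher eigenspaces of $\A_\omega$ tends to zero. Thus
\[ \hat h\big(\tfrac{m+\kappa}{2}\big)=\Theta(\log\kappa)+o(1) \]
with $\Theta$ continuous, periodic and non-constant. Choose $\rho\in C_0^\infty((0,\infty))$ with $\int\rho=0$ and $\int\rho(k)\,\Theta(\log k)\,dk\neq0$. For $\varepsilon_j=e^{-j\pi/\beta}$, the numbers
\[ \int\rho(k)\,\hat h\big(\tfrac{m+\varepsilon_jk}{2}\big)\,dk=\int h(t)\,e^{imt/2}\,\hat\rho\big(\tfrac{\varepsilon_jt}{2}\big)\,dt \]
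then have a non-zero limit. However, $\hat\rho$ is a Schwartz function which vanishes at the origin. If $t\,h(t)\to0$, the right side would tend to zero by dominated convergence. Hence $\limsup t\,|h(t)|>0$.
\end{proof}

\section{Scalar Waves up to the Horizon and Null Infinity}
\begin{proof}[Proof of Theorem~\ref{thmscalar}]
Let $s=0$ and $a<1$, and keep $r'$ in a compact set. We claim that on a polydisc of radius $\delta/P$ about any admissible point,
\begin{equation}\label{global}
\big|r\,e^{-i\omega|r_*|}\,g(\omega,\lambda;r,r')\big|\le P\,\delta^{-1/2}\qquad\text{for all }r>r_+ .
\end{equation}
On $J$ we have $|r_*|\lesssim\mu/\delta$, so the exponential is bounded. Since $\sqrt\Delta$ grows at least like $e^y$, we also have on $J$
\[ \Delta^{-1/4}w\lesssim(\mu/d)^{1/2}\quad\text{for }z\le1,\qquad\Delta^{1/4}w\lesssim(\mu/|\omega|)^{1/2}\quad\text{for }z\ge1 . \]
Thus~\eqref{global} on $J$ follows from Proposition~\ref{prphol} and~\eqref{wcompact}.

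Outside $J$, note that $\int K/\Delta-\omega r_*$ is real and can be chosen independent of $(\omega,\lambda)$. So it suffices to control $rv_+$ and $v_-$ by their values at the endpoints of $J$.

Let $z\ge z_+$, where $|K|\asymp|\omega|z^2$. Lemma~\ref{lemmajost} and Cauchy's estimate give $|h_+|\lesssim\mu/z$ and $|h_+'|\lesssim\mu/z^2$. The Riccati equation then shows that $h_++K'/(2K)=O(\mu^2/|K|)$. Hence
\[ \Phi=\int_{z_+}^z\Big(h_++\frac{K'}{2K}\Big)\,dz \]
is holomorphic and $O(\mu)$ on~\eqref{polydisc}. At the center of the polydisc, the equation is real. There the current $\im(\Delta X_I'\overline{X_I})=(K+\Delta\im h_+)|v_+|^2$ is constant, and so $\re\Phi=O(1)$. By Cauchy's estimate this bound persists on a polydisc which is smaller by a factor $\mu$. It follows that $|rv_+|$ is bounded by a multiple of its value at $z_+$.

For $z\le z_-$ and $|\sigma_0|>R$, we argue in the same way with $\Phi=\int_z^{z_-}h_-/\Delta\,dz$. This integral is $O(\mu^2z_-/|\kappa_0|)=O(\mu)$, and the conserved current is $(\im h_--K)|v_-|^2$ with $K\asymp\kappa$. For $|\sigma_0|\le R$, the function $v_-$ is bounded by~\eqref{frob}, while $|u_I(y')/W|\le P$ by Proposition~\ref{prphol} and~\eqref{Ebounds}. This proves~\eqref{global}.

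With~\eqref{global}, the proof of Lemma~\ref{lemmaconormal} gives the same bounds for $re^{-i\omega|r_*|}\hat\psi_m$ at every $r>r_+$, with $\delta^{-j-1/2}$ in place of $\delta^{-j}$. Set $\tau=1+|t-|r_*||$. We split the Fourier integral at distance $1/\tau$ from the two thresholds, as in Section~\ref{secdecay}, and obtain $O(\tau^{-1/2})$. The sum over $m$, the pointwise bound and the limit $a\to1$ are handled as before.
\end{proof}

\section{Concluding Remarks}
For each fixed $|a|<M$, the rate in~\cite{Millet} is faster than ours. By Theorem~\ref{thmsharp} and continuity in $a$, however, no rate faster than $1/t$ holds uniformly in $|a|<M$. The rate in Theorem~\ref{thmscalar} agrees at the horizon with the tail found conditionally in~\cite{Gajic}.

Several questions are not settled here. As in~\cite{FS}, our data vanish near the horizon and near infinity. Our estimates lose a finite number of derivatives, so they do not give boundedness of the energy in terms of the initial energy. We also make no claim about transversal derivatives at the horizon, which are subject to the instabilities described in~\cite{CGZ, Gajic}, nor about the behavior at the horizon for $s\neq0$.

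\begin{thebibliography}{99}
\bibitem{AMPW} L.~Andersson, S.~Ma, C.~Paganini and B.F.~Whiting, \emph{Mode stability on the real axis}, J. Math. Phys. \textbf{58} (2017), 072501.
\bibitem{Aretakis} S.~Aretakis, \emph{Decay of axisymmetric solutions of the wave equation on extreme Kerr backgrounds}, arXiv:1110.2006.
\bibitem{BT} G.~Benomio and R.~Teixeira da Costa, \emph{The Maxwell equations on full sub-extremal and extremal Kerr spacetimes}, arXiv:2512.08917.
\bibitem{CGZ} M.~Casals, S.E.~Gralla and P.~Zimmerman, \emph{Horizon instability of extremal Kerr black holes: nonaxisymmetric modes and enhanced growth rate}, Phys. Rev. D \textbf{94} (2016), 064003.
\bibitem{DRS} M.~Dafermos, I.~Rodnianski and Y.~Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. \textbf{183} (2016), 787--913.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, dlmf.nist.gov.
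\bibitem{FGW} A.J.~Fang, E.~Giorgi and J.~Wan, \emph{Wave decay and horizon instability on strongly charged extremal Kerr--Newman black holes}, arXiv:2606.29956.
\bibitem{FS} F.~Finster and J.~Smoller, \emph{Linear stability of the non-extreme Kerr black hole}, Adv. Theor. Math. Phys. \textbf{21} (2017).
\bibitem{Gajic} D.~Gajic, \emph{Azimuthal instabilities on extremal Kerr}, arXiv:2302.06636.
\bibitem{Gajic2} D.~Gajic, \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes I, II}, arXiv:2603.28874 and arXiv:2603.28861.
\bibitem{GA} K.~Glampedakis and N.~Andersson, \emph{Late-time dynamics of rapidly rotating black holes}, Phys. Rev. D \textbf{64} (2001), 104021.
\bibitem{Hintz} P.~Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
\bibitem{Hintz2} P.~Hintz, \emph{(Non-)Linear waves on asymptotically flat spacetimes II}, arXiv:2606.28008.
\bibitem{Millet} P.~Millet, \emph{Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$}, arXiv:2302.06946.
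\bibitem{Olver} F.W.J.~Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{PV} O.~Petersen and A.~Vasy, \emph{Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited}, arXiv:2608.26034.
\bibitem{SRT} Y.~Shlapentokh-Rothman and R.~Teixeira da Costa, \emph{Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range $|a|<M$}, arXiv:2007.07211 and arXiv:2302.08916.
\bibitem{Szeftel} J.~Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.
\bibitem{TdC} R.~Teixeira da Costa, \emph{Mode stability for the Teukolsky equation on extremal and subextremal Kerr spacetimes}, Comm. Math. Phys. \textbf{378} (2020), arXiv:1910.02854.
\bibitem{TP} S.A.~Teukolsky and W.H.~Press, \emph{Perturbations of a rotating black hole III}, Astrophys. J. \textbf{193} (1974), 443--461.
\bibitem{Whiting} B.F.~Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. \textbf{30} (1989), 1301--1305.
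\end{thebibliography}

\end{document}
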